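# The real-time Trotter and Zeno product formulas: counterexamples and sharp conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the Trotter product formula for unitary groups fails for form sums, already for $-\Delta+V$ with $V\ge0$. The classical sufficient condition $V\in L^2_{\rm loc}$ is optimal on the Lebesgue scale in every dimension. We also disprove the Zeno product formula: in an explicit example, the survival probability of every state tends to zero along a subsequence, at every nonzero time. We then determine exactly which functions can replace the exponential in the Zeno formula. Finally, we prove that the original Zeno formula does hold for position measurements in a class of domains containing all bounded Lipschitz domains.

## 1. Background and results

### 1.1 The Trotter formula

Let $A,B\ge0$ be self-adjoint, with densely defined form sum $A\dotplus B$. Kato [K2] proved that $(e^{-tA/n}e^{-tB/n})^n\to e^{-t(A\dotplus B)}$ strongly. It is a long-standing problem whether also

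$$(e^{-itA/n}e^{-itB/n})^n\to e^{-it(A\dotplus B)}\quad\text{strongly};\tag{T}$$

see [Ch, p. 91], [JL, Problem 11.3.9] and [ENZ]. The central case is $A=-\Delta$ and $B=V$, with $0\le V\in L^1_{\rm loc}(\mathbb R^d)$. There (T) is Nelson's definition of the Feynman path integral [Ne].

Formula (T) holds when $A+B$ is essentially self-adjoint [Tr], and hence when $0\le V\in L^2_{\rm loc}$ [K1]. For general form sums, convergence is known for modified products [Ic, JL, Ca]. For the original product, the best general result is convergence in $L^2_{\rm loc}(dt)$, due to Exner, Neidhardt and Zagrebnov [ENZ].

Write $T_V(\tau)=e^{i\tau\Delta}e^{-i\tau V}$ on $L^2(\mathbb R^d)$. "Generic" will mean "in a dense $G_\delta$ subset of the closed cone of nonnegative functions".

**Theorem 1.**

**(a)** Let $d\ge1$, $1\le p<2$ and $t\ne0$. For generic $0\le V\in L^p_{\rm loc}(\mathbb R^d)$, the sequence $T_V(t/n)^ng$ fails to converge, even weakly, for every $g\neq0$.

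**(b)** Let $d\ge3$ and $1\le p<\min(2,d/2)$. Let $D\subseteq\mathbb R^d$ be open and nonempty. For generic $0\le V\in L^p(D)$, extended by zero, $T_V(t/n)^ng$ fails to converge weakly for every $t\ne0$ and every $g$ that does not vanish a.e. on $D$.

**(c)** Let $p\ge1$, $p\ge\min(2,d/2)$ and $(d,p)\ne(2,1)$. For every $0\le V\in L^p(\mathbb R^d)$, we have $T_V(t/n)^n\to e^{-it(-\Delta\dotplus V)}$ strongly, locally uniformly in $t$.

Thus (T) is false, even for compactly supported integrable potentials on $\mathbb R^3$. The sharp local exponent is $2$ in all dimensions. The sharp global exponent is $\min(2,d/2)$ for $d\ge3$. Part (c) is classical for $p\ge2$.

### 1.2 The Zeno formula

Call $(H,P)$ a *Zeno pair* if $H\ge0$ is self-adjoint on a separable Hilbert space, $P$ is the orthogonal projection onto a closed subspace $\mathfrak h$, and $\operatorname{dom}H^{1/2}\cap\mathfrak h$ is dense in $\mathfrak h$. Let $K$ be the self-adjoint operator in $\mathfrak h$ associated with the form $\|H^{1/2}u\|^2$ on this intersection. The Zeno problem, which goes back to [Fr, MS], asks whether

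$$(Pe^{-itH/n}P)^n\to e^{-itK}\quad\text{strongly on }\mathfrak h.\tag{Z}$$

Exner and Ichinose [EI1] proved convergence in $L^2_{\rm loc}(dt)$. Formula (Z) holds if $P$ has finite rank [EI1, FL], and more generally if $\mathfrak h\subseteq\operatorname{dom}H^{1/2}$ [EINZ]. The counterexamples in [MaS] are not Zeno pairs.

Theorem 1.1 of [EI2] asserts (Z) for all Zeno pairs. The next theorem shows that this assertion is incorrect.

**Theorem 2.** There is an explicit Zeno pair, in which $H$ has compact resolvent, such that for every $t\ne0$
$$(Pe^{-itH/n_k}P)^{n_k}\to0\quad\text{strongly as }k\to\infty,\qquad n_k=\lceil |t|k^9\rceil .$$

Together with [EI1], this shows that the limit in (Z) fails to exist for almost every $t$.

Following Exner, Ichinose, Neidhardt and Zagrebnov [EINZ], call a Borel function $\phi:[0,\infty)\to\mathbb C$ *admissible* if $|\phi|\le1$, $\phi(0)=1$ and $\phi'(+0)=-i$. They proved that $(P\phi(tH/n)P)^n\to e^{-itK}$ when $\operatorname{Im}\phi\le0$, and asked whether this condition can be dropped. They conjectured that, for every admissible $\phi$, the products converge at least in $L^2_{\rm loc}(dt)$ [EINZ, Conjecture 3.6].

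**Theorem 3.** Let $\phi$ be admissible, and consider the condition
$$\operatorname{Im}\phi(x)\le C_\phi\,(1-\operatorname{Re}\phi(x))\quad\text{for some }C_\phi\ge0\text{ and all }x\ge0.\tag{S}$$

**(a)** If (S) holds, then for every Zeno pair $(P\phi(tH/n)P)^n\to e^{-itK}$ strongly on $\mathfrak h$, locally uniformly in $t\ge0$.

**(b)** If (S) fails, there are a Zeno pair and a unit vector $\psi\in\mathfrak h$ with $\liminf_n\|(P\phi(H/n)P)^n\psi\|=0$.

**(c)** For some admissible $\phi$ and some Zeno pair, convergence fails even in $L^2_{\rm loc}(dt)$.

The main physical instance of (Z) is repeated measurement of position. Facchi, Pascazio, Scardicchio and Schulman [FPSS] derived heuristically that it produces Dirichlet boundary conditions. The time-averaged statement is proved in [EI1]. The fixed-time statement in [EI2, §5] is deduced from the general assertion that Theorem 2 refutes. We prove it directly, for much rougher domains.

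An open set $\Omega\subset\mathbb R^d$ satisfies the *exterior corkscrew condition* if there is $c>0$ such that $B(x,r)\setminus\Omega$ contains a ball of radius $cr$ whenever $x\in\partial\Omega$ and $0<r\le1$. Bounded Lipschitz domains and convex domains satisfy it.

**Theorem 4.** Let $\Omega$ satisfy the exterior corkscrew condition. Let $H=-\Delta+V$, where $V$ is real and $\Delta$-bounded with relative bound less than $1$. Let $H_\Omega$ be its Dirichlet realization on $\Omega$. Then
$$(1_\Omega e^{-itH/n}1_\Omega)^n\to e^{-itH_\Omega}$$
strongly on $L^2(\Omega)$, locally uniformly in $t$.

This covers the free particle and many-body Coulomb Hamiltonians. We do not decide whether Theorem 4 holds for all open sets, or whether Theorem 1(c) holds at $(d,p)=(2,1)$.

**Conventions.** Inner products are antilinear in the first argument. $W^s$ is the $L^2$ Sobolev space of order $s$ on $\mathbb R^d$. Complex conjugation reduces Theorems 1, 2 and 4 to $t>0$, which we assume from now on.

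## 2. Two lemmas on contractions

For a family of contractions $F(\tau)$, $\tau>0$, put $S(\tau)=(I-F(\tau))/\tau$. Then $\operatorname{Re}S(\tau)\ge0$.

**Lemma 5.** Let $K$ be self-adjoint and $\lambda>0$. Suppose that, for each $f$, every weak cluster point of $u_\tau=(\lambda+S(\tau))^{-1}f$ as $\tau\downarrow0$ equals $u=(\lambda+iK)^{-1}f$. Then $F(t/n)^n\to e^{-itK}$ strongly, uniformly for $t$ in bounded subsets of $(0,\infty)$.

*Proof.* The family $u_\tau$ is bounded, so $u_\tau\rightharpoonup u$. Moreover,
$$\lambda\|u_\tau\|^2\le\operatorname{Re}\langle u_\tau,f\rangle\to\operatorname{Re}\langle u,f\rangle=\lambda\|u\|^2 .$$
Hence $u_\tau\to u$ in norm. By Chernoff's theorem [Ch, Theorem 1.1], this strong convergence of resolvents is equivalent to the conclusion. ∎

**Lemma 6.** If $0<\Gamma\le1/\tau$, then for every vector $v$
$$\|F(\tau)^nv\|\le e^{-n\tau\Gamma}\|v\|+\Gamma^{-1}\|S(\tau)v-\Gamma v\|.$$

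*Proof.* Iterate $F(\tau)v=(1-\tau\Gamma)v-\tau(S(\tau)v-\Gamma v)$ and sum the geometric series. ∎

## 3. Divergence of Trotter products: Theorem 1(a), (b)

A potential with values in $[0,2\pi/\tau]$ can produce any phase in one time step. We use this freedom, on a small set, to turn a prescribed real function into an approximate eigenvector of $T_V(\tau)$ with prescribed *negative* energy.

### 3.1 Phase conjugation

Fix $E>0$ and put $A=E-\Delta$. For $w\in L^2$ define
$$\theta(\tau)=\|e^{-i\tau V}w-e^{i\tau A}w\|=\|T_V(\tau)w-e^{i\tau E}w\|.$$
Telescoping gives, for any $f\in L^2$,
$$\|T_V(\tau)^nf-e^{in\tau E}f\|\le2\|w-f\|+n\,\theta(\tau).\tag{1}$$

**Lemma 7.** Let $V_0\ge0$ be bounded, $Z\subseteq\mathbb R^d$ measurable, and $\varphi\in L^2$ real. Suppose that $e^{i\tau A}w=\bar w$. Then there is a measurable $V$ with $0\le V-V_0\le(2\pi/\tau)1_Z$ and
$$\theta(\tau)\le2\big\|w-(1+\tfrac{i\tau}2V_0)\varphi\big\|_{L^2(Z^c)}+\tau^2\|V_0\|_\infty^2\|\varphi\|.$$

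*Proof.* On $Z$, choose $V-V_0\in[0,2\pi/\tau)$ so that $e^{-i\tau V}w=\bar w$ pointwise. Off $Z$, take $V=V_0$. Then $\theta(\tau)=\|e^{-i\tau V_0}w-\bar w\|_{L^2(Z^c)}$. Now use the inequality $|e^{-ix}(1+ix/2)-(1-ix/2)|\le x^2$ for real $x$. ∎

### 3.2 Reduction to an approximation statement

In case (a), let $X$ be the nonnegative cone of $L^p_{\rm loc}$, let $D=\mathbb R^d$, and let $I_k=\{t\}$. In case (b), let $X$ be the nonnegative cone of $L^p(D)$, and let $I_k=[1/k,k]$. In both cases $X$ is a complete metric space, and the nonnegative functions in $C_c^\infty(D)$ are dense in it.

**Proposition 8.** Let $f\in C_c^\infty(D)$ be real, $E>0$ and $k\in\mathbb N$. The following set is open and dense in $X$:
$$\mathcal O(f,E,k)=\{V:\ \forall t\in I_k\ \exists n\ge k\ \text{ such that }\|T_V(t/n)^nf-e^{itE}f\|<1/k\}.$$

*Proof of Theorem 1(a), (b) from Proposition 8.* Intersect these sets over all $k$, all rational $E>0$, and a countable family of $f$ that is dense in the real space $L^2(D)$. By Baire's theorem the intersection is a dense $G_\delta$.

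Take $V$ in this intersection and $t\in\bigcup_kI_k$. Suppose that $T_V(t/n)^ng\rightharpoonup h$. For each $f$ and $E$ there is a subsequence along which $T_V(t/n)^nf\to e^{itE}f$ in norm. Along it, unitarity gives
$$\langle f,g\rangle=\langle T_V(t/n)^nf,\,T_V(t/n)^ng\rangle\to e^{-itE}\langle f,h\rangle .$$
Two rational values of $E$ with different $e^{itE}$ force $\langle f,g\rangle=0$. Hence $g=0$ a.e. on $D$. ∎

We turn to Proposition 8. By dominated convergence, $(V,\tau)\mapsto T_V(\tau)$ is jointly strongly continuous. Since $I_k$ is compact, $\mathcal O(f,E,k)$ is open.

For density, fix $0\le V_0\in C_c^\infty(D)$ and put
$$\sigma=(A+V_0)f\in C_c^\infty(D).$$
The function $\sigma$ is real. All constants below are independent of $\tau$.

### 3.3 Density in case (a)

Let $Q=[-R,R]^d$, with $R\in\mathbb N$, be any cube containing $\operatorname{supp}f$. It suffices to find $V\in\mathcal O(f,E,k)$ with $\|V-V_0\|_{L^p(Q)}$ arbitrarily small.

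Fix $\gamma\in(p,2)$. Let $\tau=t/n$ with $n$ large, and put $\delta=\tau^\gamma$. For $N\in\mathbb N$ set
$$Y_N=\{x\in Q:\ Nx_1\bmod 1\in[0,\delta)\},\qquad h_N=\sigma\,(1-\delta^{-1}1_{Y_N}).$$
Then $|Y_N|=\delta|Q|$ and $\|h_N\|\le C\delta^{-1/2}$.

For fixed $\tau$, we have $h_N\rightharpoonup0$ in $L^2(Q)$ as $N\to\infty$. The operator $1_Qe^{-i\tau A}1_Q$ has a bounded kernel on $Q\times Q$, so it is compact. We can therefore choose $N=N(\tau)$ so that $h=h_N$ satisfies
$$\|e^{-i\tau A}h\|_{L^2(Q)}\le\tau.$$

Define
$$w=e^{-i\tau A/2}f+\frac{i\tau}2\,(h-e^{-i\tau A}h).$$
Since $f$ and $h$ are real,
$$e^{i\tau A}w=e^{i\tau A/2}f+\frac{i\tau}2(e^{i\tau A}h-h)=\bar w .$$
Also $\|w-f\|\le C\tau^{1-\gamma/2}\to0$.

Take $Z=Y_N\cup Q^c$. On $Z^c=Q\setminus Y_N$ we have $h=\sigma$. Hence, in $L^2(Z^c)$,
$$w=f-\frac{i\tau}2Af+\frac{i\tau}2(A+V_0)f+O(\tau^2)=\Big(1+\frac{i\tau}2V_0\Big)f+O(\tau^2).$$

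Lemma 7 gives $V\ge V_0$ with $\theta(\tau)=O(\tau^2)$. By (1), $V\in\mathcal O(f,E,k)$ for large $n$. Finally,
$$\|V-V_0\|_{L^p(Q)}^p\le(2\pi/\tau)^p\,\tau^\gamma|Q|\to0 .\qquad∎$$

### 3.4 Density in case (b)

Since $p<\min(2,d/2)$, we can choose $0<\beta<1/2$ and $0<\gamma<\min(1,4/d)$ with $\beta\gamma d>p$. For small $\tau$ put
$$r=\tau^\beta,\qquad\eta=r^\gamma,\qquad\ell=r/\eta,\qquad\kappa=\tau/r^2 .$$
All four quantities tend to zero with $\tau$.

*Step 1: concentrating the source.* Fix a real $\rho\in C_c^\infty(B(0,1))$ with integral $1$. Set
$$m(x)=\eta^{-d}\sum_{z\in\mathbb Z^d}\rho\Big(\frac{x-\ell z}r\Big),\qquad Z=\operatorname{supp}(\sigma m),\qquad\varphi=(A+V_0)^{-1}(\sigma m).$$
Then $\varphi$ is real and smooth, $Z\subset D$, and $|Z|\le C\eta^d$.

The function $m$ is $\ell\mathbb Z^d$-periodic. Its Fourier coefficients are $\hat\rho(2\pi\eta z)$, $z\in\mathbb Z^d$, where $\hat\rho(\xi)=\int e^{-i\xi\cdot x}\rho(x)\,dx$. In particular its mean is $1$, so $m-1=\Delta b$ with $b$ periodic of mean zero.

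Choose $s>0$ with $d<4+s<4/\gamma$. Since $|\hat\rho(\xi)|^2\le C|\xi|^{-s}$, the mean of $|b|^2$ is at most
$$C\ell^4\eta^{-s}\sum_{z\ne0}|z|^{-4-s}\le Cr^{4-\gamma(4+s)}\to0 .$$
For $g\in W^2$,
$$|\langle\sigma(m-1),g\rangle|=|\langle b,\Delta(\sigma g)\rangle|\le C\|b\|_{L^2(\operatorname{supp}\sigma)}\|g\|_{W^2}.$$
Thus $\sigma m\to\sigma$ in $W^{-2}$. For integers $j\ge0$ we also have
$$\|\sigma m\|_{W^j}\le C_j\eta^{-d/2}r^{-j}\le C_jr^{-2-j},$$
because $\gamma d<4$. The operator $A+V_0:W^{j+2}\to W^j$ is an isomorphism for every integer $j\ge-2$. Therefore
$$\|\varphi-f\|\to0,\qquad\|\varphi\|_{W^{2j}}\le C_jr^{-2j}\quad(j\ge0).\tag{2}$$

*Step 2: the approximate eigenvector.* Let $w=e^{-i\tau A/2}\varphi$. Then $e^{i\tau A}w=\bar w$. Also $\|w-\varphi\|\le C\kappa$, so $w\to f$ in $L^2$.

Fix $J\ge2$ with $\kappa^J=o(\tau)$. By Taylor's formula and (2),
$$w=\sum_{j<J}\frac{(-i\tau/2)^j}{j!}A^j\varphi+O(\kappa^J)\quad\text{in }L^2 .$$
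On the open set $Z^c$ we have $A\varphi=-V_0\varphi$. Since $A$ is local, $A^j\varphi=-A^{j-1}(V_0\varphi)$ there. For $j\ge2$, (2) then gives
$$\tau^j\|A^j\varphi\|_{L^2(Z^c)}\le C_j\tau\kappa^{j-1}=o(\tau).$$
Hence $w=(1+\frac{i\tau}2V_0)\varphi+o(\tau)$ in $L^2(Z^c)$. Lemma 7 yields $V\in X$ with $\theta(\tau)=o(\tau)$ and
$$\|V-V_0\|_p^p\le C\tau^{\beta\gamma d-p}\to0 .$$

*Step 3: all times at once.* With $V$ and $w$ held fixed, the function $\theta$ is Lipschitz with constant
$$\|Vw\|+\|Aw\|\le C+\frac{2\pi}\tau\|1_Zw\|+Cr^{-2}=o(1/\tau).$$
Here $\|1_Zw\|\to0$ because $w\to f$ and $|Z|\to0$.

For $t\in[1/k,k]$ take $n=\lceil t/\tau\rceil$. Then $|t/n-\tau|\le k\tau^2$, so $\theta(t/n)=o(\tau)$ uniformly in $t$. Applying (1) with step $t/n$ shows that $V\in\mathcal O(f,E,k)$ for small $\tau$. ∎

## 4. Convergence of Trotter products: Theorem 1(c)

For $p\ge2$ the result follows from [Tr, K1]. In the remaining cases $d\le3$, and either $p>d/2$ or $(d,p)=(3,3/2)$. By Sobolev's inequality, multiplication by $V^{1/2}$ is then bounded from $W^1$ to $L^2$.

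Put
$$U=e^{i\tau\Delta},\qquad V_\tau=\frac{1-e^{-i\tau V}}{i\tau},\qquad w=|V_\tau|^{1/2},$$
so that $w^2\le\min(V,2/\tau)$. For $\lambda>0$ let
$$G=\Big(\lambda+\frac{1-U}\tau\Big)^{-1},\qquad R=GU=\tau\sum_{n\ge1}(1+\lambda\tau)^{-n}U^n .$$
These operators are normal, with norm at most $1/\lambda$. They satisfy $\lambda GG^*\le\operatorname{Re}G$ and $G=(\tau+R)/(1+\lambda\tau)$. Hence, for any real function $a$ with $a^2\le2/\tau$,
$$\|aR\|^2=\|Ra\|^2=\|aG\|^2\le\lambda^{-1}(2+\|aRa\|).\tag{3}$$

**Lemma 9.** There is $\lambda>0$ such that $\|wRw\|\le1/2$ for all small $\tau$.

*Proof.* First let $p>d/2$. The dispersive estimate and Hölder's inequality give $\|wU^nw\|\le\|V\|_p(n\tau)^{-d/(2p)}$. For $\lambda\tau\le1$ it follows that
$$\|wRw\|\le\|V\|_p\int_0^\infty e^{-\lambda s/2}s^{-d/(2p)}\,ds.$$
This is small for large $\lambda$.

Now let $(d,p)=(3,3/2)$. We claim that, uniformly in $\lambda$ and $\tau$,
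$$0\le a\le\sqrt{2/\tau},\quad\|a\|_3\le\varepsilon\le1\quad\Longrightarrow\quad\|aRa\|\le C\varepsilon.\tag{4}$$
The argument adapts the level-set method of Keel and Tao [KT].

The scaling $a(x)\mapsto\sqrt\tau\,a(\sqrt\tau x)$ preserves $\|a\|_3$ and reduces (4) to $\tau=1$. Then $R=\sum_{n\ge1}c_nU^n$ with $0\le c_n\le1$. Let
$$X_0=\{a>\varepsilon\},\qquad X_j=\{2^{-j}\varepsilon<a\le2^{1-j}\varepsilon\}\quad(j\ge1).$$
Chebyshev's inequality gives $|X_j|\le8^j$. The kernel of $U^n$ is bounded by $|n|^{-3/2}$, so
$$\|1_{X_j}U^n1_{X_k}\|\le\min\big(1,\ |n|^{-3/2}2^{3(j+k)/2}\big).$$

For $j\le k$, write $R=R'+R''$, where $R'$ contains the terms with $n\le N:=2^{(j+3k)/2}$. Then
$$\|1_{X_j}R'\|^2\le N\sum_{n\in\mathbb Z}\|1_{X_j}U^n1_{X_j}\|\le CN4^j,\qquad\|1_{X_j}R''1_{X_k}\|\le CN^{-1/2}2^{3(j+k)/2}.$$
These bounds, and the same bounds for $R^*$, give for all $j,k$
$$\|1_{X_j}R1_{X_k}\|\le C\,2^{j+k}\,2^{-|j-k|/4}.$$

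Put $a_j=a1_{X_j}$. We have $2^j\|a_j\|_\infty\le2\varepsilon$ for $j\ge1$, and $\|a_0\|_\infty\le\sqrt2$. Hence
$$\|a_jRa_k\|\le C\varepsilon\,2^{-|j-k|/4}\qquad\text{for }(j,k)\ne(0,0).$$
For the remaining block, $\|a_0Ra_0\|\le\|a_0\|_2^2\sum_{n\ge1} n^{-3/2}\le C\varepsilon^2$, since $|X_0|\le1$. Schur's test for the block matrix proves (4).

Finally, split $w=a+b$, where $a=w1_{\{V>M\}}$ and $0\le b\le\sqrt M$. Given $\varepsilon$, a large $M$ makes $\|a\|_3\le\varepsilon$ for all $\tau$. By (3) and (4),
$$\|wRw\|\le C\varepsilon+C\sqrt{M/\lambda}+M/\lambda .$$
Choose first $\varepsilon$, then $M$, then $\lambda$. ∎

Fix this $\lambda$, and take $F(\tau)=T_V(\tau)=U-i\tau UV_\tau$ in Lemma 5. Then
$$u_\tau=Gf-iRV_\tau u_\tau .$$
Lemma 9 and (3) give $\|wu_\tau\|\le2\|wGf\|\le C\|f\|$.

Let $u_\tau\rightharpoonup u$ along a sequence. For $g\in C_c^\infty$, dominated convergence shows that both $wg$ and $(\overline{V_\tau}/w)g$ tend to $V^{1/2}g$ in $L^2$. (The quotient is taken to be $0$ where $w=0$.) It follows that $V^{1/2}u\in L^2$, that $wu_\tau\rightharpoonup V^{1/2}u$, and that
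$$\langle g,V_\tau u_\tau\rangle\to\langle V^{1/2}g,V^{1/2}u\rangle.$$
We can therefore pass to the limit in
$$\lambda U^{-1}u_\tau+\frac{U^{-1}-1}\tau u_\tau+iV_\tau u_\tau=U^{-1}f .$$
This gives $\lambda u+i(-\Delta+V)u=f$ in distributions. Since $Vu=V^{1/2}(V^{1/2}u)\in W^{-1}$, we get $u\in W^1$. Thus $u=(\lambda+i(-\Delta\dotplus V))^{-1}f$, and Lemma 5 applies. ∎

## 5. Failure of the Zeno formula: Theorem 2

The example consists of infinitely many independent three-level atoms. When measurements occur at rate about $k^9$, the top level of the $k$-th atom acts as a level of negative energy. The resulting resonance makes that atom leak out of the measured subspace.

### 5.1 One atom

On $\mathbb C^3$, with basis $|0\rangle,|1\rangle,|2\rangle$, let
$$H_k=\operatorname{diag}(0,\ k^6,\ 2\pi k^9-k^6),\qquad a_k=k^{-4}\qquad(k\ge1).$$
Let $P_k$ be the projection onto the span $\mathfrak h_k$ of the orthonormal vectors
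$$\xi_k=\sqrt{1-a_k^2}\,|0\rangle+a_k\frac{|1\rangle-|2\rangle}{\sqrt2},\qquad e=\frac{|1\rangle+|2\rangle}{\sqrt2}.$$
The unit vector
$$\psi_k=\frac{\xi_k+a_ke}{\sqrt{1+a_k^2}}=\frac{\sqrt{1-a_k^2}\,|0\rangle+\sqrt2a_k|1\rangle}{\sqrt{1+a_k^2}}\in\mathfrak h_k$$
satisfies
$$\|\psi_k-|0\rangle\|=O(k^{-4}),\qquad\langle\psi_k,H_k\psi_k\rangle\le2k^{-2}.\tag{5}$$

Fix $t>0$. Put $n_k=\lceil tk^9\rceil$, $\tau=t/n_k$ and $F_k=P_ke^{-i\tau H_k}P_k$. We claim that
$$\|F_k^{n_k}\psi_k\|\to0\qquad(k\to\infty).\tag{6}$$

Write $(1-e^{-i\tau H_k})/\tau=\operatorname{diag}(0,s_1,s_2)$. Since $1/\tau=k^9+O(1)$,
$$\operatorname{Re}s_1=\frac{1-\cos(\tau k^6)}\tau\sim\frac{k^3}2,\qquad\operatorname{Im}s_1=\frac{\sin(\tau k^6)}\tau\sim k^6 .$$
Also $e^{-2\pi i\tau k^9}=1+O(\tau)$, so $s_2=\bar s_1+O(1)$. Therefore
$$\sigma:=\frac{s_1+s_2}2\sim\frac{k^3}2,\qquad\rho:=\frac{s_1-s_2}2\sim ik^6 .$$

In the basis $(\xi_k,e)$ of $\mathfrak h_k$,
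$$S:=\frac{I-F_k}\tau=\begin{pmatrix}a_k^2\sigma&a_k\rho\\a_k\rho&\sigma\end{pmatrix}.$$
Let $v=\xi_k-(a_k\rho/\sigma)e$. Then $\|v-\xi_k\|$ and $\|v-\psi_k\|$ are $O(1/k)$, and
$$Sv=a_k^2(\sigma-\rho^2/\sigma)\,\xi_k=2k(1+o(1))\,\xi_k .$$
Thus $\|Sv-2kv\|=o(k)$. Lemma 6 with $\Gamma=2k$ gives $\|F_k^{n_k}v\|\le e^{-2kt}\|v\|+o(1)$. This proves (6).

### 5.2 All atoms

Let $\mathfrak H=\bigotimes_{k\ge1}\mathbb C^3$, with reference vector $|0\rangle$ in each factor. It has the orthonormal basis $|j_1j_2\ldots\rangle$, where only finitely many $j_k$ are nonzero.

Let $H=\sum_kH_k$, which is diagonal in this basis. It is nonnegative and has compact resolvent. Let $P$ be the strong limit of the decreasing projections $P_1\otimes\dots\otimes P_m\otimes I$.

By (5), the product vectors $\Psi_m=\psi_{m+1}\otimes\psi_{m+2}\otimes\cdots$ exist, and their distance from the product of reference vectors tends to zero. So the vectors $g\otimes\Psi_m$, with $m\ge1$ and $g\in(\mathbb C^3)^{\otimes m}$, are dense in $\mathfrak H$. Applying $P$, we see that the vectors
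$$f=g\otimes\Psi_m,\qquad g\in\mathfrak h_1\otimes\dots\otimes\mathfrak h_m,\tag{7}$$
are dense in $P\mathfrak H$. They lie in $\operatorname{dom}H^{1/2}$ by (5), because $\sum k^{-2}<\infty$. Hence $(H,P)$ is a Zeno pair.

Both $P$ and $e^{-i\tau H}$ factor between the $k$-th atom and the remaining atoms. So $Pe^{-i\tau H}P$ is the tensor product of $F_k$ with a contraction. For $f$ as in (7) and $k>m$, (6) gives
$$\|(Pe^{-itH/n_k}P)^{n_k}f\|\le\|F_k^{n_k}\psi_k\|\,\|f\|\to0 .$$
Density completes the proof. ∎

## 6. Admissible functions: Theorem 3

Put $F(\tau)=P\phi(\tau H)P$ on $\mathfrak h$ and $s_\tau(x)=(1-\phi(\tau x))/\tau$. Then $S(\tau)=Ps_\tau(H)P$. Admissibility gives a constant $M$ such that
$$\operatorname{Re}s_\tau\ge0,\qquad|s_\tau(x)|\le\min(Mx,2/\tau),\qquad s_\tau(x)\to ix\ \text{ locally uniformly as }\tau\downarrow0.\tag{8}$$

### 6.1 Proof of (a)

Condition (S) says that $\operatorname{Im}s_\tau\ge-C_\phi\operatorname{Re}s_\tau$. Hence
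$$|s_\tau|\le(1+2C_\phi)\operatorname{Re}s_\tau+\operatorname{Im}s_\tau.$$
Let $u_\tau=(1+S(\tau))^{-1}f$. Taking real and imaginary parts in $\|u_\tau\|^2+\langle u_\tau,s_\tau(H)u_\tau\rangle=\langle u_\tau,f\rangle$ yields
$$\langle u_\tau,|s_\tau|(H)u_\tau\rangle\le C.\tag{9}$$

Let $u\in\mathfrak h$ be a weak limit of $u_\tau$ along a sequence, and let $\Pi_R=1_{[0,R]}(H)$. By (8) and (9), $\|H^{1/2}\Pi_Ru\|^2\le C$ for all $R$. So $u\in\operatorname{dom}H^{1/2}$.

For $g\in\mathfrak h\cap\operatorname{dom}H^{1/2}$, the Cauchy–Schwarz inequality, (8) and (9) give
$$|\langle(1-\Pi_R)g,s_\tau(H)u_\tau\rangle|\le C\|H^{1/2}(1-\Pi_R)g\|,$$
uniformly in $\tau$. On the range of $\Pi_R$, we have $s_\tau(H)\to iH$ in norm. Letting $\tau\to0$ and then $R\to\infty$, we obtain
$$\langle g,u\rangle+i\langle H^{1/2}g,H^{1/2}u\rangle=\langle g,f\rangle .$$
Thus $u=(1+iK)^{-1}f$, and Lemma 5 applies. ∎

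### 6.2 Proof of (b) and (c)

**Proposition 10.** Let $\phi$ be admissible, and let $x_k,\varepsilon_k,\delta_k>0$ with $\delta_k\to0$. Let $\mathcal T$ be the set of $t>0$ such that
$$1-\phi(tx_k)=t\varepsilon_k(\delta_k-i)\quad\text{for all large }k .$$
Then there are a Zeno pair, a unit vector $\psi\in\mathfrak h$, and integers $n_k\to\infty$ such that $F(t/n_k)^{n_k}\psi\to0$ for every $t\in\mathcal T$.

*Proof.* Put $\mu_k=\delta_k^{-2}$ and $a_k=\delta_k^{5/4}$. Passing to a subsequence and choosing the integers $n_k$ inductively, we arrange that $\delta_1\le1/16$ and that

- $n_k\ge\mu_1+\dots+\mu_k$ and $n_k\ge\mu_k/\varepsilon_k$;
- $|s_\tau(\mu_k)-i\mu_k|\le1$ for $0<\tau\le k/n_k$;
- $\delta_{k+1}\le n_k^{-4}$.

In particular, $\delta_{k+1}\le\delta_k^8$.

Take a Hilbert space with orthonormal basis $\omega,z_k,p_k,q_k$ ($k\ge1$). Define
$$H\omega=Hz_k=0,\qquad Hp_k=\mu_kp_k,\qquad Hq_k=n_kx_kq_k .$$
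Define positive numbers by $\beta_k^2=\mu_k/(4\varepsilon_kn_k)\le1/4$ and $\alpha_k^2=3/4-\beta_k^2$. Set
$$e_k=\alpha_kz_k+\tfrac12p_k+\beta_kq_k,\qquad\psi=b\,\omega+\sum_ka_k\Big(p_k-\frac{z_k}{2\alpha_k}\Big),$$
where $b>0$ is chosen so that $\|\psi\|=1$.

The vectors $\psi,e_1,e_2,\ldots$ are orthonormal. They lie in $\operatorname{dom}H^{1/2}$, since $\sum a_k^2\mu_k=\sum\delta_k^{1/2}<\infty$. Their closed span $\mathfrak h$ therefore defines a Zeno pair.

Fix $t\in\mathcal T$, let $\tau=t/n_k$, and let $k\to\infty$. We have
$$S(\tau)\psi=\sigma_0\psi+\sum_j\rho_je_j,\qquad S(\tau)e_k=\rho_k\psi+\sigma_ke_k.$$
Here $\sigma_0=\sum_j a_j^2s_\tau(\mu_j)=O(1)$ and $\rho_j=a_js_\tau(\mu_j)/2$, while
$$\sigma_k=\tfrac14s_\tau(\mu_k)+\beta_k^2s_\tau(n_kx_k)=\tfrac14\big(i\mu_k+\mu_k(\delta_k-i)\big)+O(1)=\frac1{4\delta_k}+O(1).$$
Also $\rho_k\sim\frac i2\delta_k^{-3/4}$. By (8) and our choices,
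$$\sum_{j<k}|\rho_j|\le Mn_{k-1}\le M\delta_k^{-1/4},\qquad\sum_{j>k}|\rho_j|\le\tau^{-1}\sum_{j>k}a_j=O(1).$$

Let $v=\psi-(\rho_k/\sigma_k)e_k$. Then $\|v-\psi\|=O(\delta_k^{1/4})$, and
$$S(\tau)v=(\sigma_0-\rho_k^2/\sigma_k)\psi+\sum_{j\ne k}\rho_je_j=\delta_k^{-1/2}\big(v+o(1)\big).$$
Lemma 6 with $\Gamma=\delta_k^{-1/2}$ finishes the proof. ∎

*Proof of (b).* If (S) fails, choose $x_k$ with $\operatorname{Im}\phi(x_k)>k(1-\operatorname{Re}\phi(x_k))$. Put
$$\varepsilon_k=\operatorname{Im}\phi(x_k),\qquad\delta_k=\frac{1-\operatorname{Re}\phi(x_k)}{\varepsilon_k}.$$
Since $|\phi|\le1$, we have $\varepsilon_k>0$ and $0<\delta_k<1/k$. Then $1\in\mathcal T$, and Proposition 10 applies. ∎

*Proof of (c).* For $k\ge2$ take $x_k=(k!)^3$, $\delta_k=1/k$ and $\varepsilon_k=1/k^2$. On the disjoint intervals $[x_k/k,kx_k]$ define
$$\phi(x)=1-(x/x_k)\,\varepsilon_k(\delta_k-i).$$
Elsewhere put $\phi(x)=e^{-ix}$. Since $|1-y(\delta-i)|\le1$ for $0\le y\le\delta\le1$, this $\phi$ is admissible. Here $\mathcal T=(0,\infty)$. Proposition 10 and dominated convergence give, for every $T>0$,
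$$\int_0^T\|F(t/n_k)^{n_k}\psi-e^{-itK}\psi\|^2\,dt\to T .\qquad∎$$

## 7. Position measurements: Theorem 4

Adding a constant to $V$ multiplies both sides by the same phase, so we may assume $H\ge1$. Then $\operatorname{dom}H=W^2$, and $\|h\|_{W^2}\le C\|Hh\|$. The form $q$ of $H$ satisfies $q(h)\asymp\|h\|_{W^1}^2$.

Let $P=1_\Omega$, and let $K$ be the operator in $L^2(\Omega)$ associated with $q$ on
$$\mathcal Q=\{h\in W^1:\ h=0\text{ a.e. off }\Omega\}.$$
Put $\delta(x)=\min(1,\operatorname{dist}(x,\Omega^c))$. For $0<\ell<1$ let $\Omega_\ell=\{x\in\Omega:\delta(x)<\ell\}$.

Mollifying $1_{\{\delta>\ell/2\}}$ gives a smooth cutoff $0\le\zeta_\ell\le1$. It vanishes where $\delta\le\ell/4$, equals $1$ where $\delta\ge3\ell/4$, and satisfies $|\nabla^j\zeta_\ell|\le C_j\ell^{-j}$.

### Step 1: Hardy's inequality

We use the pointwise method of [Ha]. Let $h\in\mathcal Q$. If $x\in\Omega$ and $\delta(x)<1$, then $h$ vanishes on a ball of radius $c\delta(x)$ inside $B(x,2\delta(x))$. The standard potential estimate [GT, Lemma 7.16] gives, for almost every such $x$,
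$$|h(x)|\le C\int_{B(x,2\delta(x))}\frac{|\nabla h(y)|}{|x-y|^{d-1}}\,dy\le C\delta(x)\,\mathcal M|\nabla h|(x).$$
Here $\mathcal M$ is the Hardy–Littlewood maximal operator, which is bounded on $L^2$. Hence
$$\|h/\delta\|_{L^2(\Omega)}^2\le C_0\,q(h)\qquad(h\in\mathcal Q).\tag{10}$$
It follows that $\zeta_\ell h\to h$ in $W^1$ as $\ell\to0$. So $\mathcal Q$ is the closure of $C_c^\infty(\Omega)$ in $W^1$, and $K=H_\Omega$.

### Step 2: boundary decay in the domain of $K$

This is a weighted estimate of the type used in [Da]. Fix $0<\varepsilon\le1/2$ with $\varepsilon^2C_0\le1/2$. Let $g\in\operatorname{dom}K$ and $\omega=(\delta+\ell)^{-\varepsilon}$.

The weight $\omega$ is bounded and Lipschitz. On $\Omega$ it satisfies $\omega^2\le1/\delta$ and $|\nabla\omega|\le\varepsilon\omega/\delta$. By (10),
$$q(\omega g)=\operatorname{Re}\langle\omega^2g,Kg\rangle+\|g\nabla\omega\|^2\le\|g/\delta\|_{L^2(\Omega)}\|Kg\|+\tfrac12q(\omega g).$$
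Thus $q(\omega g)$ is bounded uniformly in $\ell$. By (10) again, so are $\|\omega g/\delta\|_{L^2(\Omega)}$ and $\|\omega\nabla g\|$. Since $\omega\ge(2\ell)^{-\varepsilon}$ on $\Omega_\ell$,
$$\|g/\delta\|_{L^2(\Omega_\ell)}+\|\nabla g\|_{L^2(\Omega_\ell)}\le C_g\ell^\varepsilon .$$

Put $r_\ell=2\nabla\zeta_\ell\cdot\nabla g+g\Delta\zeta_\ell$. For every $h\in W^1$, integration by parts gives
$$q(h,\zeta_\ell g)=q(\zeta_\ell h,g)-\langle h,r_\ell\rangle=\langle h,\zeta_\ell Kg-r_\ell\rangle.$$
Hence $\zeta_\ell g\in\operatorname{dom}H$, and
$$H(\zeta_\ell g)=\zeta_\ell Kg-r_\ell,\qquad r_\ell=0\text{ off }\Omega_\ell,\qquad\|r_\ell\|\le C_g\ell^{\varepsilon-1}.\tag{11}$$

### Step 3: the discrete resolvent

Let $f\in L^2(\Omega)$ with $\|f\|=1$. Take $F(\tau)=Pe^{-i\tau H}P$ and $u_\tau=(1+S(\tau))^{-1}f$. Pairing the resolvent equation with $u_\tau$ and taking real parts gives
$$\|u_\tau\|^2+\frac1{2\tau}\|(1-e^{-i\tau H})u_\tau\|^2=\operatorname{Re}\langle u_\tau,f\rangle\le1.\tag{12}$$

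Let $m(x)=(1-e^{-ix})/(ix)$, with $m(0)=1$, and put $v_\tau=m(\tau H)u_\tau$. Then
$$u_\tau+iPHv_\tau=f,\qquad\|v_\tau\|_{W^2}\le C\|Hv_\tau\|\le C\tau^{-1/2}.\tag{13}$$
From now on let $\ell=\tau^\beta$, where $\frac1{2(1+\varepsilon)}<\beta<\frac12$.

### Step 4: $v_\tau$ is small outside $\Omega$

Choose an even $\chi\in C_c^\infty(-2,2)$ that equals $1$ on $[-1,1]$. Checking the intervals $[0,1]$, $[1,4]$ and $[4,\infty)$ separately, we find
$$|m(x)-\chi(\sqrt x)|\le C|1-e^{-ix}|\qquad(x\ge0).$$
By (12), $\|v_\tau-\chi(\sqrt{\tau H})u_\tau\|\le C\sqrt\tau$.

The operator $\cos(s\sqrt H)$ enlarges supports by at most $|s|$. For bounded $V$ this is the classical finite speed of propagation. It extends to our $V$ because the operators $-\Delta+V1_{\{|V|\le N\}}$ are uniformly bounded below and converge to $H$ in the strong resolvent sense.

As in [CGT], write
$$\chi(\sqrt{\tau H})=\frac1{2\pi}\int\hat\chi(s)\cos(s\sqrt{\tau H})\,ds .$$
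Let $\Sigma=\{x:\operatorname{dist}(x,\Omega)\ge c\ell/2\}$. Since $u_\tau$ vanishes off $\Omega$, only $|s|\ge c\ell/(2\sqrt\tau)$ contributes to $\chi(\sqrt{\tau H})u_\tau$ on $\Sigma$. As $\hat\chi$ decays rapidly and $\beta<1/2$, this contribution is $O(\tau^N)$ for every $N$. Therefore
$$\|v_\tau\|_{L^2(\Sigma)}\le C\sqrt\tau.\tag{14}$$

### Step 5: $v_\tau$ is small near the boundary

Let $\{x_j\}$ be a maximal $\ell$-separated subset of $\partial\Omega$. The balls $B_j=B(x_j,2\ell)$ cover $\Omega_\ell$ and have bounded overlap. By the corkscrew condition, each $B_j$ contains a ball $B_j'\subset\Sigma$ of radius $c\ell/2$.

By Poincaré's inequality, $v_\tau$ differs in $L^2(B_j)$ from some affine function by at most $C\ell^2\|\nabla^2v_\tau\|_{L^2(B_j)}$. The norms of an affine function in $L^2(B_j)$ and $L^2(B_j')$ are comparable, with constants depending only on $c$ and $d$. Hence
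$$\|v_\tau\|_{L^2(B_j)}\le C\|v_\tau\|_{L^2(B_j')}+C\ell^2\|\nabla^2v_\tau\|_{L^2(B_j)}.$$
Square, sum over $j$, and use (13) and (14). This gives
$$\|v_\tau\|_{L^2(\Omega_\ell)}\le C(\tau^{1/2}+\ell^2\tau^{-1/2})\le C\ell^2\tau^{-1/2}.\tag{15}$$

### Step 6: passage to the limit

Let $g\in\operatorname{dom}K$. Pair the equation in (13) with $\zeta_\ell g$ and use (11):
$$\langle\zeta_\ell g,u_\tau\rangle+i\langle\zeta_\ell Kg,v_\tau\rangle-i\langle r_\ell,v_\tau\rangle=\langle\zeta_\ell g,f\rangle .$$
By (11) and (15),
$$|\langle r_\ell,v_\tau\rangle|\le C_g\ell^{1+\varepsilon}\tau^{-1/2}=C_g\tau^{\beta(1+\varepsilon)-1/2}\to0 .$$

Suppose $u_\tau\rightharpoonup u$ along a sequence. Then also $v_\tau\rightharpoonup u$, because $m(\tau H)^*\to I$ strongly. We obtain
$$\langle(1-iK)g,u\rangle=\langle g,f\rangle\qquad\text{for all }g\in\operatorname{dom}K.$$
Thus $u=(1+iK)^{-1}f$, and Lemma 5 completes the proof. ∎
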